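\documentclass[a4paper,10pt]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{enumerate}
\usepackage{hyperref}

\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{coro}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\providecommand{\C}{}\renewcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\di}{\mathrm{d}}
\newcommand{\ee}{\mathrm{e}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\abs}[1]{\lvert #1\rvert}
\newcommand{\norm}[1]{\lVert #1\rVert}
\DeclareMathOperator{\per}{per}
\DeclareMathOperator{\diag}{diag}
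\DeclareMathOperator{\tr}{Tr}
\DeclareMathOperator{\supp}{supp}

\title{Local inhomogeneous circular law without flatness}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We prove a local law for the eigenvalues of an $n\times n$ random matrix with independent,
centered entries and an arbitrary variance profile. The entries need four moments and a
small ball bound, and the profile enters the error through one deterministic parameter.
For every doubly stochastic profile with variances at most $1/W$, the circular law holds
with rate $W^{-1+o(1)}$ and down to the scale $W^{-1/2+o(1)}$, in the bulk and at the edge,
however slowly $W$ grows. Both exponents are optimal. For comparable variances, the factor
$n^\eps$ in the local law of Alt, Erd\H{o}s and Kr\"uger is replaced by $\log n$.
If the variances are only bounded above by $C/n$, a local law holds on some polynomial
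scale away from the origin, and we show by an example that the optimal one can fail.
\end{abstract}

\section{Introduction}

The eigenvalues of a large $n\times n$ matrix $X$ with centered i.i.d.\ entries of variance
$1/n$ fill the unit disk uniformly. This is the \emph{circular law} \cite{Girko,Bai,TV}.
Its \emph{local} version \cite{BYY,Yin} says that uniformity persists in disks of radius
$n^{-1/2+\eps}$. For i.i.d.\ entries with $4+\delta$ moments, G\"otze, Naumov and
Tikhomirov \cite{GNT} proved a local law that loses only powers of $\log n$.

If the variances $s_{ij}=\E\abs{x_{ij}}^2$ depend on the indices, then the eigenvalues
follow a measure $\sigma$ determined by the profile $S=(s_{ij})$. Alt, Erd\H{o}s and
Kr\"uger \cite{AEK} proved the corresponding local law in the bulk, with error
$n^{-1+\eps}\eta^{-2}$ on the scale $\eta$. They assume that the entries have all moments
and a density, and that $S$ is \emph{flat},
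\begin{equation}\label{eq:flat}
 s_*/n\le s_{ij}\le s^*/n .
\end{equation}
In \cite{AEK2} they included the edge and relaxed the density assumption, and Alt and
Kr\"uger \cite{AK} allowed correlations. These works retain flatness. Nemish \cite{Nemish}
treated the cyclic block profile that arises from matrix products.

For general profiles with zero or large entries, the known results concern the global
scale. Cook, Hachem, Najim and Renfrew \cite{CHNR} replaced the lower bound in
\eqref{eq:flat} by quantitative irreducibility. After earlier work on wide bands
\cite{JJLO,Tikhomirov}, Han \cite{Han} proved the circular law for periodic band matrices
of any diverging width. Very recently, Han and Song \cite{HS} proved it for all doubly
stochastic profiles with $s_{ij}\le 1/W$ and $W\to\infty$, together with a global law for
general profiles. They compare $\abs{\det(X-z)}^2$ with its expectation, the permanent of
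$\abs z^2+S$, through a fourth moment bound and concentration. Their estimate on the
difference of the logarithms is $o(n)$, and $O(n/\sqrt{\log W})$ for regularized entries.
A local law on the optimal scale requires precision about $n/W$.

In this paper we make that comparison with the required precision. We attach to $S$ and
$z$ a number $d\in[1,n]$ and determine $\log\abs{\det(X-z)}^2$ up to an error
$d\exp(C\sqrt{\log(\ee n/d)})$, with exponential tails. We have $d\le n/W$ for doubly
stochastic profiles and $d=O(1)$ for flat ones, uniformly in $z$. If the rows of $S$ fall
into $N$ classes of comparable rows, as for flat and block band profiles, we obtain the
sharp error $O(N\log(\ee n/N))$. The local law follows by integration in $z$.

We use no resolvents, no stability analysis and no bound on the smallest singular value.
We expose the rows of $X$ one at a time and follow the conditional expectation of
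$\abs{\det(X-z)}^2$. The main point is that its increments are small because two rows
cannot contribute the same direction to a determinant. For general profiles we make this
quantitative with Lyons' monotonicity theorem for determinantal measures \cite{Lyons}.

The case $z=0$ concerns the Godsil--Gutman and Barvinok estimators of the permanent
\cite{FRZ,CV,RZ}. Costello and Vu \cite{CV} conjectured that
$\abs{\det X}^2=n^{O(1)}\per S$ with high probability for flat $S$.
Theorem~\ref{thm:det}(ii) confirms this for entries that satisfy (B) and (C) below with
fixed constants. We do not study the spectral radius or the eigenvectors, for which we
refer to \cite{AEK,AEK2}.

\paragraph{Notation}
We write $[n]=\{1,\dots,n\}$. Products, quotients and inequalities of vectors are meant
componentwise, and $b^I=\prod_{i\in I}b_i$. The submatrix of $A$ with rows $I$ and columns
$J$ is $A_{I,J}$, and the empty permanent is one. The spectral radius is $\rho(\cdot)$.
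Traces, the Euclidean and operator norms $\norm{\cdot}$ and the Hilbert--Schmidt norm
$\norm{\cdot}_{\mathrm{HS}}$ are not normalized. Inequalities between Hermitian matrices are
meant as quadratic forms. Unless stated otherwise, $C$ and $c$ are positive constants that
depend only on $\mu$ from (B).

\section{Main results}

Let $S=(s_{ij})$ be any nonnegative $n\times n$ matrix, $n\ge2$. Let
$x_{ij}=\sqrt{s_{ij}}\,\chi_{ij}$, where the $\chi_{ij}$ are independent real or complex
random variables with $\E\chi_{ij}=0$ and $\E\abs{\chi_{ij}}^2=1$.

\medskip\noindent\textbf{Assumptions}: We always assume (B) and (C). Condition (A) is
assumed only where it is mentioned.
\begin{enumerate}[(A)]
\item There are $\Theta\ge1$ and a partition of $[n]$ into $N$ classes such that
$s_{ij}\le\Theta s_{i'j}$ for all $j$ whenever $i$ and $i'$ lie in the same class.
\item $\E\abs{\chi_{ij}}^4\le\mu$ for all $i,j$.
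\item There is $\Lambda\ge1$ such that $\P(\abs{\chi_{ij}-\zeta}\le\eps)\le3\eps^{1/\Lambda}$
for all $i,j$, all $\zeta\in\C$ and all $\eps>0$.
\end{enumerate}

\begin{rem}
Flat profiles satisfy (A) with $N=1$ and $\Theta=s^*/s_*$. A small ball bound
$M\eps^\gamma$ with $M\ge3$ and $\gamma\le 1$ implies (C) with $\Lambda=\gamma^{-1}\log M$,
by raising it to the power $1/\log M$. Thus $\Lambda=O(1)$ for bounded densities on $\R$
or $\C$, which is the case quoted in the abstract and the introduction. The density
assumption of \cite{AEK} gives $\Lambda=O(\log n)$. Condition (C) cannot be dropped: with
atoms, even the global circular law can fail for doubly stochastic profiles with
polynomially small entries \cite[Section~1.2]{HS}.
\end{rem}

We call a pair of positive vectors $v,w\in\R^n$ \emph{admissible} if $S^tv\le w$. For such
a pair and $\tau\ge0$ we set
\[
 u=\frac vw,\qquad \Phi_\tau(u)=\sum_i(\tau u_i-1-\log u_i),\qquad
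 \kappa_i=\max_j\frac{v_is_{ij}}{w_j}.
\]

\begin{defi}[Density of states and control parameter]
With infima over all admissible pairs and the Laplacian in the sense of distributions, let
\[
 L(\tau)=\inf\Phi_\tau(u),\qquad \sigma=\frac1{4\pi n}\Delta_zL(\abs z^2),\qquad
 d(\tau)=\max\Big\{1,\ \inf\Big(\Phi_\tau(u)-L(\tau)+\sum_i\kappa_i\Big)\Big\}.
\]
\end{defi}

We have $L(\tau)\ge n\log\tau$, and we allow $\tau=0$ in what follows only if
$L(0)>-\infty$. Since $\sum_i\kappa_i\le\sum_{i,j}v_is_{ij}/w_j\le n$, we have
$d(\tau)\le n$.

\begin{pro}[Properties of $\sigma$ and $d$]\label{pro:prop}\leavevmode
\begin{enumerate}[(i)]
\item $\sigma$ is a rotationally symmetric probability measure on
$\{\abs z^2\le\rho(S)\}$. For flat $S$ it is the density of states of \cite{AEK}.
\item If $S$ is doubly stochastic, then $\sigma$ is uniform on the unit disk and
$d(\tau)\le\sum_i\max_js_{ij}$ for all $\tau$.
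\item If (A) holds, then $d(\tau)\le\Theta N$ for all $\tau$.
\item If $s_{ij}\le s^*/n$ for all $i,j$ and $\tau\ge\tau_*>0$, then
$d(\tau)\le Cn^{1-c_*}$, where $c_*=(1+(s^*/\tau_*)^2)^{-1}$. If in addition
\begin{equation}\label{eq:irr}
 (S+S^2+\dots+S^k)_{ij}\ge s_*/n\qquad\text{for all }i,j,
\end{equation}
then $d(\tau)\le C$. Here $C$ depends only on $s^*,\tau_*$ and, in the second bound, on
$s_*,k$.
\end{enumerate}
\end{pro}

We denote the eigenvalues of $X$ by $\zeta_1,\dots,\zeta_n$ and write
\[
 \mathrm{Err}(f)=\Big|\frac1n\sum_{i=1}^nf(\zeta_i)-\int f\,\di\sigma\Big| .
\]

\begin{thm}[Local inhomogeneous circular law]\label{thm:main}
Let $f\in C_0^2(\C)$ and $t\ge0$. Then
\begin{equation}\label{eq:main}
 \P\Big(\mathrm{Err}(f)>\frac{\cE(t)}{n}\norm{\Delta f}_{L^1}\Big)\le4\ee^{-t}
\end{equation}
in each of the following two cases.
\begin{enumerate}[(i)]
\item (Arbitrary profile) The number $d\in[1,n]$ satisfies $d\ge d(\abs z^2)$ for all
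nonzero $z\in\supp\Delta f$, and
\begin{equation}\label{eq:E1}
 \cE(t)=(d+t)\exp\Big(C\Lambda^{1/3}\sqrt{\log(\ee n/d)}\Big).
\end{equation}
\item (Comparable rows) Condition (A) holds and, with $C$ depending on $\mu$ and $\Theta$,
\begin{equation}\label{eq:E2}
 \cE(t)=C\big(N\log(\ee n/N)+\Lambda(N+t)\big).
\end{equation}
\end{enumerate}
\end{thm}

To pass to a scale $\eta>0$ around $z_0\in\C$, let
$f_{z_0,\eta}(z)=\eta^{-2}f((z-z_0)/\eta)$, so that
$\norm{\Delta f_{z_0,\eta}}_{L^1}=\eta^{-2}\norm{\Delta f}_{L^1}$. We take
$t=p\,d\log(\ee n/d)\ge p\log n$ in case (i) and $t=p\log n$ in case (ii).
Proposition~\ref{pro:prop} then gives the following.

\begin{coro}\label{cor}
Let $p\ge1$, $z_0\in\C$, $\eta>0$ and $f\in C_0^2(\C)$. With probability at least
$1-4n^{-p}$ we have
$\mathrm{Err}(f_{z_0,\eta})\le p\,\delta_n\eta^{-2}\norm{\Delta f}_{L^1}$, where
\begin{enumerate}[(a)]
\item $\delta_n=W^{-1}\exp\big(C\Lambda^{1/3}\sqrt{\log(\ee W)}\big)$ if $S$ is doubly
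stochastic and $s_{ij}\le1/W\le 1$;
\item $\delta_n=C\Lambda n^{-1}\log n$ if $S$ is flat;
\item $\delta_n=n^{-c_*}\exp\big(C\Lambda^{1/3}\sqrt{\log n}\big)$ if $s_{ij}\le s^*/n$ and
$\supp\Delta f_{z_0,\eta}\subset\{\abs z^2\ge\tau_*\}$. Under \eqref{eq:irr} one may replace
$c_*$ by $1$.
\end{enumerate}
In (b) and (c), $C$ also depends on the constants in the respective hypotheses.
\end{coro}

For $\Lambda=O(\log n)$ the exponential factors are $n^{o(1)}$, and (b) contains the local
law of \cite{AEK} with $(\log n)^2$ in place of $n^\eps$. One might hope that $c_*$ can
always be replaced by $1$ in (c). This is false, even on the global scale.

\begin{pro}[The upper bound alone gives no universal rate]\label{pro:counter}
There is $f\in C_0^\infty(\C)$ with $\supp\Delta f\subset\{\abs z^2\ge1/4\}$ and the
following property. For each integer $k\ge4$ there are $c_k>0$ and, for arbitrarily large
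$n$, matrices $X$ with $s_{ij}\le2k/n$, $\mu=3$ and $\Lambda=1$ such that
$\P(\mathrm{Err}(f)\ge c_kn^{-3/k})\ge1/3$.
\end{pro}

\begin{rem}[Optimality]\label{rem:opt}
Let $X$ be a direct sum of $N=n/W$ independent complex Ginibre matrices of size $W$. Its
mean eigenvalue density is $\pi^{-1}\P(\mathrm{Poisson}(W\abs z^2)<W)$. This density has
second moment $\frac12+\frac1{2W}$, and it differs from the circular law by order one
within distance $W^{-1/2}$ of the unit circle. Hence the rate and the scale in (a) are
optimal up to the exponential factor. For real Ginibre blocks, the representation of
$(\det X)^2$ as a product of $\chi^2$ variables gives
$\E\log\abs{\det X}^2=L(0)-\frac N2\log W+O(N)$. So the error \eqref{eq:E2} in
Theorem~\ref{thm:det} has the correct order. We expect that, for fixed $\Lambda$, the
exponential factor in \eqref{eq:E1} can always be replaced by $C\log(\ee n/d)$. We do not
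prove this.
\end{rem}

\subsection{Short outline of the proof}

It suffices to show that $\log\abs{\det(X-z)}^2$ is close to $L(\tau)$, where
$\tau=\abs z^2$. In Section~\ref{sec:per} we show that $\log\per(\tau+S)$ equals $L(\tau)$
up to $O(d\ell)$, where $\ell=\log(\ee n/d)$.

Let $Z_m$ be the conditional expectation of $\abs{\det(X-z)}^2$ when $m$ rows are still
unexposed. This martingale runs from the permanent $Z_n$ to the squared determinant $Z_0$.
Exposing row $i$ lowers $\log Z_m$ on average by at most a multiple of $r_i$, the largest
share of $Z_m$ that a single direction in the random part of that row can carry. With
$V_m=\sum_ir_i$, the loss per step is therefore of order $V_m/m$.

Under (A), exchanging two rows shows that $V_m\le\Theta^2N$. In general no two rows need
to be comparable. We then amplify the worst direction in every row by a factor $1+K$. This
multiplies $Z_m$ by at least $(1+K)^{V_m}$. Although the directions depend on the exposed
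rows, the amplified quantity has expectation at most $\ee^{Cd(K+\ell)}Z_n$. Thus
$V_m\log K$ is bounded by the loss accumulated so far plus $Cd(K+\ell)$. Gronwall's
inequality bounds the total loss by $d(K+\ell)\ee^{C\ell/\log K}$, and we optimize in $K$.

\section{The permanent and the variational problem}\label{sec:per}

Fix $\tau$ and $d\in[d(\tau),n]$, and set $\ell=\log(\ee n/d)$. We choose an admissible
pair with
\begin{equation}\label{eq:pair}
 \Phi_\tau(u)-L(\tau)+\sum_i\kappa_i\le2d
\end{equation}
and define
\begin{equation}\label{eq:P}
 P_{ij}=\frac{v_is_{ij}}{w_j},\qquad b=\tau u,\qquad q=1-b,\qquad
 \theta_i(J)=\sum_{j\in J}P_{ij}.
\end{equation}
Then $P_{ij}\le\kappa_i$, the column sums of $P$ are at most one, and
\begin{equation}\label{eq:scale}
 u^{[n]}\per(\tau+S)=\per(\diag b+P)=\sum_{I\subset[n]}b^{I^c}\per P_{I,I},\qquad
 u^{[n]}\ee^{\Phi_\tau(u)}=\ee^{-\sum_iq_i}.
\end{equation}

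\begin{pro}\label{pro:per}
We have $L(\tau)\le\log\per(\tau+S)\le L(\tau)+17d\ell$.
\end{pro}

The upper bound rests on two lemmas, which we use again in Section~\ref{sec:local}. The
first is a standard extension of Br\`egman's inequality to nonnegative matrices, cf.\
\cite{Soules}.

\begin{lem}\label{lem:bregman}
There are $\gamma_i\ge0$ with $\sum_i\gamma_i\le10d\ell$ such that
$\per P_{I,J}\le\prod_{i\in I}\ee^{-1}(\theta_i(J)+\gamma_i)$ whenever $\abs I=\abs J$.
\end{lem}

\begin{proof}
Let $\gamma_i=\kappa_i\big(3+2\log(1+\theta_i([n])/\kappa_i)\big)$, and $\gamma_i=0$ if
$\kappa_i=0$. Since $\sum_i\theta_i([n])\le n$ and $\sum_i\kappa_i\le2d$, Jensen's inequality
gives $\sum_i\gamma_i\le6d+4d\log(1+n/(2d))\le10d\ell$.

We may assume that $P_{I,J}$ has no zero row. Let $k_i=\lceil\theta_i(J)/\kappa_i\rceil$.
Row $i$, divided by $\kappa_i$, is a convex combination of $0$--$1$ vectors with at most
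$k_i$ ones. By \cite{Bregman}, a $0$--$1$ matrix with row sums at most $k_i$ has permanent
at most $\prod_i(k_i!)^{1/k_i}$. By multilinearity,
$\per P_{I,J}\le\prod_{i\in I}\kappa_i(k_i!)^{1/k_i}$. Finally, $k!\le\ee k(k/\ee)^k$ and
$\ee^x\le1+2x$ on $[0,1]$ give $\ee(k!)^{1/k}\le k+2\log(\ee k)$.
\end{proof}

The second lemma sums over $I$. Its proof uses random arrival times, in the spirit of the
entropy proofs in \cite{Radha,AR}.

\begin{lem}\label{lem:sum}
For every vector $\beta\ge0$,
\[
 \sum_{I\subset[n]}b^{I^c}\prod_{i\in I}\frac{\theta_i(I)+\beta_i}{\ee}
 \le\exp\Big(\sum_i(\beta_i-q_i)+5d\ell\Big).
\]
\end{lem}

\begin{proof}
The proof works for any vector $b\ge0$ with $q=1-b$, so by continuity we may assume
$b,\beta>0$. Let $a_i(t)=tq_i^2/(1-tq_i)\ge0$ for $t\in[0,1]$. We claim that for all $h>0$
\begin{equation}\label{eq:scalar}
 -\int_0^1(h+a_i)\,\di t=\log b_i-h+q_i,\qquad
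 \int_0^1\big[\log(h+a_i)-(1-t)(h+a_i)\big]\di t\ge\log h-h+q_i .
\end{equation}
The identity follows from $q_i+a_i=q_i/(1-tq_i)$. The inequality says that the convex
function
\[
 F(h)=\int_0^1\log\Big(1+\frac{a_i}h\Big)\di t+\frac h2-\int_0^1(1-t)a_i\,\di t
\]
is at least $q_i$. If $q_i\le0$, this follows from $a_i\le\abs{q_i}$. If $q_i>0$, then
$F'(q_i)=0$, and $F(q_i)=q_i$ because
$\int_0^1(1-t)q_i/(1-tq_i)\,\di t=-\int_0^1\log(1-tq_i)\,\di t$.

Let $\delta=d/n$. We mark indices at random during the time interval $[0,1]$. If $I_t$ is
the set marked before time $t$, an unmarked index $i$ is marked at rate
\[
 \lambda_i(t)=\beta_i+a_i(t)+\frac{\theta_i(I_t\setminus\{i\})+2\kappa_i}{t\vee\delta}.
\]
The probability that the final marked set is $I$ equals
\[
 \nu(I)=\E\Big[\prod_{i\in I}\lambda_i(t_i)\prod_{i=1}^n
 \exp\Big(-\int_0^{t_i}\lambda_i(t)\,\di t\Big)\Big].
\]
In this expectation, and for the rest of the proof, $(t_i)_{i\in I}$ are independent and
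uniform on $[0,1]$, $t_i=1$ for $i\notin I$, and $I_t=\{j\in I:t_j<t\}$. In particular, the
function $\lambda_i$ is independent of $t_i$. With $h_i=\theta_i(I)+\beta_i$ we have
\begin{equation}\label{eq:rates}
 \E\lambda_i(t)\le h_i+a_i(t)+\frac{2\kappa_i}{t\vee\delta},\qquad
 \E\log\lambda_i(t)\ge\log(h_i+a_i(t))+\log\frac t{t\vee\delta}.
\end{equation}
The first bound is clear. For the second, write $(t\vee\delta)\lambda_i(t)=\xi+\kappa_i$.
Then $\xi$ is the sum of a positive constant and the independent terms
$\xi_j=P_{ij}\mathbf 1(t_j<t)\le\kappa_i$, $j\in I\setminus\{i\}$. Since $\xi_j$ is
independent of $\xi-\xi_j$, we have $\E[\xi_j/\xi]\ge\E\xi_j\cdot\E(\xi+\kappa_i)^{-1}$, and
the same holds for the constant term. Summing gives
$1\ge\E\xi\cdot\E(\xi+\kappa_i)^{-1}$, so $\E\log(\xi+\kappa_i)\ge\log\E\xi$ by Jensen's
inequality. Moreover $\E\xi\ge t(h_i+a_i(t))$, because $P_{ii}\le\kappa_i$. This proves
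\eqref{eq:rates}.

The two error terms in \eqref{eq:rates} integrate to $2\kappa_i\ell$ and $-\delta$. Hence
Jensen's inequality, \eqref{eq:rates} and \eqref{eq:scalar} yield
\[
 \log\nu(I)\ge\sum_{i\in I}\log h_i+\sum_{i\notin I}\log b_i+\sum_i(q_i-h_i)-4d\ell-d .
\]
The column sums of $P$ are at most one, so $\sum_ih_i\le\abs I+\sum_i\beta_i$. The lemma now
follows from $\sum_I\nu(I)=1$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:per}]
The upper bound follows from \eqref{eq:pair}, \eqref{eq:scale} and the two lemmas with
$\beta=\gamma$. For the lower bound we use, as in \cite{HS}, Gurvits' form of Schrijver's
inequality \cite{Gurvits,GS}: for every nonnegative matrix $A$ and every doubly stochastic
matrix $\Pi$,
\begin{equation}\label{eq:gurvits}
 \log\per A\ge\sum_{i,j}\Big[\Pi_{ij}\log\frac{A_{ij}}{\Pi_{ij}}
 +(1-\Pi_{ij})\log(1-\Pi_{ij})\Big].
\end{equation}
Since $L$ is nondecreasing in the entries of $S$ and the permanent is continuous, we may
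assume that all $s_{ij}>0$. Then every $u>0$ with $\rho(\diag(u)S)\le1$ comes from an
admissible pair: take the left Perron vector $w$ of $\diag(u)S$ and $v=uw$. If
$\tau\ge\rho(S)$, then $u=1/\tau$ gives $L(\tau)\le n\log\tau\le\log\per(\tau+S)$.

Let $\tau<\rho(S)$. The set $\{u>0:\rho(\diag(u)S)\le1\}$ is bounded, and $\Phi_\tau$
diverges when a component of $u$ tends to zero. Hence $\Phi_\tau$ has a minimizer $u$ on
this set. The set contains no critical point of $\Phi_\tau$, so $\rho(\diag(u)S)=1$. Let
$w$ and $w'$ be the left and right Perron vectors. The Lagrange condition reads
$1-\tau u=\lambda ww'$ with $\lambda>0$. Define $P,b,q$ by \eqref{eq:P} from the pair
$(uw,w)$. Then $P$ has column sums one, $Pq=q$ and $0<q\le1$. Thus
$\Pi=\diag b+P\diag q$ is doubly stochastic.

We apply \eqref{eq:gurvits} to $A=\diag b+P$. For $i\ne j$ we have
$A_{ij}/\Pi_{ij}=1/q_j$. Furthermore $A_{jj}\ge\Pi_{jj}$ and
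$1-\Pi_{jj}=\sum_{i\ne j}\Pi_{ij}=q_jy_j$, where $y_j=1-P_{jj}$. Using
$(1-x)\log(1-x)\ge-x$, we see that column $j$ contributes at least
\[
 -q_jy_j\log q_j-q_jy_j+q_jy_j\log(q_jy_j)=q_j(y_j\log y_j-y_j)\ge-q_j .
\]
By \eqref{eq:scale}, $\log\per(\tau+S)\ge\Phi_\tau(u)\ge L(\tau)$.
\end{proof}

\section{Proofs of Propositions~\ref{pro:prop} and~\ref{pro:counter}}

By H\"older's inequality, weighted geometric means of admissible pairs are admissible.
Moreover, $\Phi_\tau(u)$ is jointly convex in $(\log\tau,\log u)$. We also need a criterion
for optimality. In the notation \eqref{eq:P},
\begin{equation}\label{eq:crit}
 w=S^tv,\quad q\ge0,\quad Pq=q\qquad\Longrightarrow\qquad\Phi_\tau(u)=L(\tau).
\end{equation}
Indeed, for another admissible pair $(v',w')$, Jensen's inequality gives
$\log(w_j'/w_j)\ge\sum_iP_{ij}\log(v_i'/v_i)$. Summing against $q_j$ yields
$\sum_iq_i\log(u_i'/u_i)\le0$. By convexity,
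$\Phi_\tau(u')-\Phi_\tau(u)\ge-\sum_iq_i\log(u_i'/u_i)\ge0$.

\begin{proof}[Proof of Proposition~\ref{pro:prop}]
(i) The function $L$ is nondecreasing, concave in $\tau$ and convex in $\log\tau$. Hence it
is differentiable for $\tau>0$, the function $L(\abs z^2)$ is subharmonic, and
$\sigma(\{\abs z^2\le\tau\})=\tau L'(\tau)/n$. For $\tau>\rho(S)$, the pair
$w=(1-S^t/\tau)^{-1}1$, $v=w/\tau$ is admissible, so $L(\tau)=n\log\tau$. This proves the
first claim.

Let $S$ be flat and $0<\tau<\rho(S)$. By \cite[Section~4]{AEK}, the density of states
defined there gives mass $\frac\tau n\sum_iu_i$ to $\{\abs z^2\le\tau\}$, where
$u=v_1/S^tv_1=v_2/Sv_2$ for positive vectors that satisfy
\[
 \frac1{v_1}=Sv_2+\frac\tau{S^tv_1},\qquad\frac1{v_2}=S^tv_1+\frac\tau{Sv_2}.
\]
For the pair $(v_1,S^tv_1)$ we get $q=v_1Sv_2=v_2S^tv_1$ and therefore $Pq=q$. By
\eqref{eq:crit} this pair is optimal, so $L'(\tau)=\sum_iu_i$ and the two measures agree.

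(ii) The constant pair $(1,\max\{1,\tau\})$ is optimal, by \eqref{eq:crit} if $\tau\le1$ and
by $L(\tau)\ge n\log\tau$ otherwise. It has $\kappa_i\le\max_js_{ij}$, and it gives
$L(\tau)=n(\tau-1)$ for $\tau\le1$.

(iii) If $i$ lies in the class $\cC$, then
$w_j\ge\Theta^{-1}s_{ij}\sum_{i'\in\cC}v_{i'}$ for every admissible pair. Hence
$\sum_{i\in\cC}\kappa_i\le\Theta$.

(iv) For $\tau\ge s^*$ the pair $(1,\tau)$ gives $d(\tau)=1$, so let
$\tau\in[\tau_*,s^*]$. Take an admissible pair with $\Phi_\tau(u)\le L(\tau)+1$. Replacing
$v$ by $\min\{v,w/\tau\}$, we may assume that $u\le1/\tau$.

Let $B=s^*/\tau_*$, $\eps=n^{-c_*}$ and $M=(1-\eps)S^t\diag u$. The entries of $M$ are at
most $B/n$, and $Mw\le(1-\eps)w$. So its eigenvalues satisfy $\abs{\lambda_j}\le1-\eps$ and
$\sum_j\abs{\lambda_j}^2\le\norm M_{\mathrm{HS}}^2\le B^2$. We bound $(1-M)^{-1}$ as in
Carleman's inequality. The squared singular values $x_j$ of $1-M$ satisfy
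\[
 \sum_j(x_j-1-\log x_j)=\norm M_{\mathrm{HS}}^2
 -2\sum_j\operatorname{Re}\big(\lambda_j+\log(1-\lambda_j)\big)
 \le B^2\big(3+2\log(1/\eps)\big).
\]
All terms on the left are nonnegative, so $\norm{(1-M)^{-1}}\le C\eps^{-B^2}$. The pair
$w'=(1-M)^{-1}1\ge1$, $v'=(1-\eps)uw'$ is admissible. It satisfies
$\Phi_\tau(u')\le L(\tau)+1+Cn\eps$ and
$\sum_i\kappa_i'\le\frac Bn\sum_iw_i'\le C\eps^{-B^2}$. Since $\eps^{-B^2}=n\eps$, the first
bound follows.

Now assume \eqref{eq:irr}. The pair $(1,s^*)$ shows that $L(\tau)\le n\log s^*$, so the
nonnegative numbers $-\log(\tau u_i)$ have sum at most $Cn$. For each $\delta>0$ there is
thus $u_*\in(0,1)$, independent of $n$, such that $u_i<u_*$ for at most $\delta n$ indices.
Iterating $w\ge S^t(uw)$ gives $w_j\ge\sum_iv_i[S(\diag(u)S)^{l-1}]_{ij}$ for all $l\ge1$.
Paths with an exceptional intermediate index contribute at most $l\delta(s^*)^l/n$ to
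$(S^l)_{ij}$. Choosing $\delta$ small and summing over $l\le k$, we obtain
$kw_j\ge u_*^k\frac{s_*}{2n}\sum_iv_i$. Hence $\sum_i\kappa_i\le C$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pro:counter}]
Constants in this proof may depend on $k$. Let $M$ be a large integer,
$m=\lfloor M^{1-3/k}\rfloor$ and $n=kM+2m$. Divide $[n]$ into blocks $I_1,\dots,I_k$ of size
$M$ and single indices $a_l,a_l'$, $l\le m$. Let $s_{ij}=1/M$ on the sets
\[
 I_r\times I_r,\quad I_r\times I_{r+1}\ (r<k),\quad I_k\times\{a_l\},\quad\{(a_l,a_l')\},
 \quad\{a_l'\}\times I_1,
\]
and $s_{ij}=0$ elsewhere. For $\omega\in\{\frac12,\frac32\}^m$, let $S^\omega$ be obtained by
multiplying the entry $(a_l,a_l')$ by $\omega_l$ for each $l$. Define $L^\omega$ and
$\sigma^\omega$ accordingly.

Let $\tau\in[\frac14,\frac12]$. Averaging geometrically over the symmetries of $S$, we find
an admissible pair with $\Phi_\tau(u)\le L(\tau)+1$ that is constant on each block, on the
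$a_l$ and on the $a_l'$. For such pairs admissibility means
\[
 (1-u_1)w_1\ge\tfrac mMu_{a'}w_{a'},\quad(1-u_{r+1})w_{r+1}\ge u_rw_r,\quad
 w_a\ge u_kw_k,\quad w_{a'}\ge\tfrac1Mu_aw_a .
\]
Given $u$, a positive solution $w$ exists if and only if all $u_r<1$ and
\begin{equation}\label{eq:cycle}
 u_au_{a'}\le\frac{M^2}m\prod_{r=1}^k\frac{1-u_r}{u_r}.
\end{equation}
In particular, by convexity we may assume $u_a=u_{a'}$. The choice $u_r=1-1/M$,
$u_a=u_{a'}=M^{-k}$ shows that $L(\tau)\le kM(\tau-1)+Cm\log M$. The function
$\tau x-1-\log x$ is at least $\log\tau$, and at least $\tau-1+(1-x)/2$ for $x\le1$.
Therefore $1-u_r\le Cm(\log M)/M$, and \eqref{eq:cycle} gives $u_a^2\le CM^{-1}(\log M)^k$.
Dividing $v_{a_l}$ by $\omega_l$ produces an admissible pair for $S^\omega$. Hence
\[
 L^\omega(\tau)\le L(\tau)+\sum_l\log\omega_l+o(m),\qquad
 \text{uniformly for }\tau\in[\tfrac14,\tfrac12].
\]
For $\tau>2$ we have $L^\omega(\tau)=L(\tau)=n\log\tau$, because all row sums are at most $2$.

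Let $f\in C_0^\infty(\C)$ be radial with $\Delta f=f_1-f_2$, where $f_1$ and $f_2$ are smooth
radial probability densities supported in $\{\frac14\le\abs z^2\le\frac12\}$ and
$\{3\le\abs z^2\le4\}$. Choose $\omega$ uniformly at random. Since $\E\log\omega_l<0$, we have
$\int f\,\di\sigma-\int f\,\di\sigma^\omega\ge cm/n$ with probability $1-o(1)$.

Given $\omega$, let $X$ be complex Gaussian with profile $S^\omega$. Without the
conditioning, $X$ has independent entries and profile $S$. In both descriptions (B) and (C)
hold with $\mu=3$ and $\Lambda=1$. With probability $1-o(1)$, the average
$\frac1n\sum_if(\zeta_i)$ differs from one of the two integrals by at least $cm/(2n)$. So the
claim holds either for $X$ itself or for $X$ conditioned on some value of $\omega$.
\end{proof}

\section{Local law}\label{sec:local}

\subsection{Local law for the determinant}

\begin{thm}\label{thm:det}
Let $z\in\C$ with $L(\abs z^2)>-\infty$, and let $t\ge0$. Then
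\[
 \P\Big(\big|\log\abs{\det(X-z)}^2-L(\abs z^2)\big|>\cE(t)\Big)\le3\ee^{-t}
\]
holds (i) with \eqref{eq:E1} for every $d\in[d(\abs z^2),n]$, and (ii) with \eqref{eq:E2}
under (A).
\end{thm}

We keep the notation of Section~\ref{sec:per} with $\tau=\abs z^2$. In case (ii) we take
$d=\min\{n,\Theta N\}$. Let $y_1,\dots,y_n\in\C^n$ be the rows, written as column vectors, of
$Y=\diag(v)^{1/2}(X-z)\diag(w)^{-1/2}$. With the standard basis vectors $e_i$,
\[
 A_i:=\E\,y_iy_i^*=b_ie_ie_i^*+D_i,\qquad D_i=\diag(P_{i1},\dots,P_{in}).
\]
The \emph{mixed discriminant} of $n\times n$ matrices $M_1,\dots,M_n$ is
\[
 \cD(M_1,\dots,M_n)=\langle\Omega,(M_1\otimes\dots\otimes M_n)\Omega\rangle,\qquad
 \Omega=\sum_{\pi}\operatorname{sgn}(\pi)\,e_{\pi(1)}\otimes\dots\otimes e_{\pi(n)},
\]
where the sum runs over permutations. It is symmetric and multilinear. On positive
semidefinite arguments it is nonnegative and hence monotone. Moreover,
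$\cD(g_1g_1^*,\dots,g_ng_n^*)=\abs{\det(g_1,\dots,g_n)}^2$. In particular, $\cD$ vanishes if
two arguments are multiples of the same matrix $gg^*$.

For $U\subset[n]$, the set of unexposed rows, let $Z(U)=\cD(M_1,\dots,M_n)$ with $M_i=A_i$
for $i\in U$ and $M_i=y_iy_i^*$ for $i\notin U$. Then
\begin{equation}\label{eq:ends}
 Z([n])=u^{[n]}\per(\tau+S)\ge\exp\Big(-\sum_iq_i-2d\Big),\qquad
 Z(\emptyset)=u^{[n]}\abs{\det(X-z)}^2,
\end{equation}
where we used Proposition~\ref{pro:per}, \eqref{eq:pair} and \eqref{eq:scale}.

Let $Z(U)>0$ and $i\in U$. Replacing $A_i$ by a matrix $M$ turns $Z(U)$ into
$Z(U)\tr(B_iM)$ for some $B_i\ge0$ that depends only on the exposed rows. Thus
$\tr(B_iA_i)=1$ and $Z(U\setminus\{i\})=Z(U)\,y_i^*B_iy_i$. We define
\[
 r_i=r_i(U)=\norm{D_i^{1/2}B_iD_i^{1/2}}\le1,\qquad V(U)=\sum_{i\in U}r_i(U).
\]
Applying $D_i^{1/2}$ to a top unit eigenvector of $D_i^{1/2}B_iD_i^{1/2}$, we obtain a vector
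$g_i$ with
\begin{equation}\label{eq:g}
 g_ig_i^*\le D_i,\qquad\norm{g_i}^2\le\kappa_i,\qquad g_i^*B_ig_i=r_i .
\end{equation}

\begin{lem}[Exposing one row]\label{lem:row}
Let $\vartheta=1/(64\Lambda)$. If $Z(U)>0$ and $i\in U$, then
\[
 \E\Big[\Big(\frac{Z(U\setminus\{i\})}{Z(U)}\Big)^{-\vartheta}\,\Big|\,(y_j)_{j\notin U}\Big]
 \le1+C\vartheta r_i+Cr_i^{3/2}.
\]
\end{lem}

This lemma is proved in Appendix~\ref{app}. It implies that almost surely $Z(U)>0$ for all
$U$. The next two results bound $V(U)$. For a related use of comparable arguments in a mixed
discriminant, see \cite{Barvinok}.

\begin{lem}[Exclusion for comparable rows]\label{lem:A}
Under (A) we have $V(U)\le\Theta^2N$ for all $U$.
\end{lem}

\begin{proof}
Write $Z(U)=\sum_{R\subset U}Z_R$, where $Z_R$ has the argument $D_j$ for $j\in R$ and
$b_je_je_j^*$ for $j\in U\setminus R$. For $i,j\in R$, let $Z_R(j,i)$ be obtained from $Z_R$ by
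replacing $D_j$ with $g_ig_i^*$. Then $r_iZ(U)=\sum_{R\ni i}Z_R(i,i)$.

Fix $R$, a class $\cC$ and $i\in R\cap\cC$. For $j\in R\cap\cC$ let $c_j=v_j/(\Theta v_i)$. By (A)
and \eqref{eq:g},
\[
 c_jg_ig_i^*\le D_j\le\Theta^2c_jD_i .
\]
The upper bound and the symmetry of $\cD$ give $Z_R(i,i)\le\Theta^2c_jZ_R(j,i)$. This also holds
for $j=i$, since $\Theta^2c_i\ge1$. Next, write $D_j=c_jg_ig_i^*+(D_j-c_jg_ig_i^*)$ for all
$j\in R\cap\cC$ and expand $Z_R$. All terms are nonnegative, and those with two copies of
$g_ig_i^*$ vanish. Hence $\sum_{j\in R\cap\cC}c_jZ_R(j,i)\le Z_R$. Together these bounds give
$Z_R(i,i)\le\Theta^2Z_R/\abs{R\cap\cC}$. We sum over $i$, $\cC$ and $R$.
\end{proof}

\begin{pro}[Exclusion for arbitrary profiles]\label{pro:key}
For every $K\ge1$,
\[
 \sum_{U\subset[n]}\binom n{\abs U}^{-1}\E\big[(1+K)^{V(U)}Z(U)\big]
 \le\ee^{Cd(K+\ell)}Z([n]).
\]
\end{pro}

\begin{proof}
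\emph{Step 1: Amplification.} Let $Z^K(U)$ be obtained from $Z(U)$ by replacing $A_i$ with
$A_i+Kg_ig_i^*$ for all $i\in U$. Expand $Z(U)$ using $A_i=g_ig_i^*+(A_i-g_ig_i^*)$. After
division by $Z(U)$, the terms define the law of a random set $T\subset U$, the set of rows
that use $g_ig_i^*$. Under this law $i\in T$ has probability $r_i$, and $Z^K(U)/Z(U)$ is the
mean of $(1+K)^{\abs T}$. By Jensen's inequality,
\begin{equation}\label{eq:tilt}
 (1+K)^{V(U)}Z(U)\le Z^K(U).
\end{equation}

\emph{Step 2: Removing the vectors $g_i$.} For a family $\cY$ of $k$ vectors and
$\abs J=n-k$, let $\omega_\cY(J)=\abs{\det(\cY,(e_j)_{j\in J})}^2$. For other sizes of $J$ let
$\omega_\cY(J)=0$. We claim that for every $g\in\C^n$ and every increasing function $F\ge0$ on
the subsets of $[n]$,
\begin{equation}\label{eq:lyons}
 \sum_J\omega_{(\cY,g)}(J)F(J)\le\norm g^2\sum_J\omega_\cY(J)F(J).
\end{equation}
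We may assume that $(\cY,g)$ is linearly independent. Then $\omega_\cY(J)$ is the Gram
determinant of $\cY$ times $\det Q_{J,J}$, where $Q$ is the orthogonal projection onto
$H=\cY^\perp$. The weights $\det Q_{J,J}$, $\abs J=\dim H$, form the determinantal probability
measure $\mathbf P^H$. By \cite[Theorem~6.2]{Lyons}, $\mathbf P^{H'}$ is stochastically dominated
by $\mathbf P^H$ whenever $H'\subset H$. Adding $g$ to $\cY$ shrinks $H$ and multiplies the Gram
determinant by at most $\norm g^2$. This proves \eqref{eq:lyons}.

For $E\subset U$, let $\cY_E$ consist of $(y_i)_{i\notin U}$ and $(e_i)_{i\in E}$. By
multilinearity,
\[
 Z^K(U)=\sum_{U=E\sqcup T\sqcup R}b^EK^{\abs T}\sum_J
 \omega_{(\cY_E,(g_i)_{i\in T})}(J)\per P_{R,J}.
\]
Lemma~\ref{lem:bregman} bounds $\per P_{R,J}$ by an increasing function of $J$. We apply
\eqref{eq:lyons} once for each $i\in T$, use $\norm{g_i}^2\le\kappa_i$ and sum over $T$. With
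$\gamma_i'=\gamma_i+\ee K\kappa_i$, the result is
\begin{equation}\label{eq:W}
 Z^K(U)\le\widehat Z(U):=\sum_{E\subset U}b^E\sum_J\omega_{\cY_E}(J)
 \prod_{i\in U\setminus E}\frac{\theta_i(J)+\gamma_i'}{\ee}.
\end{equation}

\emph{Step 3: Averaging.} Only sets $J$ with $J\cap E=\emptyset$ and
$\abs J=\abs{U\setminus E}$ contribute to \eqref{eq:W}. For them,
\[
 \E\,\omega_{\cY_E}(J)=\per(\diag b+P)_{U^c,(E\cup J)^c}
 =\sum_{E'\subset U^c\setminus J}b^{E'}\per P_{I\setminus U,I\setminus J},\qquad
 I=(E\cup E')^c.
\]
Using Lemma~\ref{lem:bregman} again, we get
\[
 \E\widehat Z(U)\le\sum_{I\subset[n]}b^{I^c}\ee^{-\abs I}
 \sum_{\substack{J\subset I\\\abs J=\abs{I\cap U}}}\
 \prod_{i\in I\cap U}\big(\theta_i(J)+\gamma_i'\big)
 \prod_{i\in I\setminus U}\big(\theta_i(I\setminus J)+\gamma_i\big).
\]
Let $\alpha\in(0,1)$. We multiply by $\alpha^{\abs U}(1-\alpha)^{n-\abs U}$ and sum over $U$ at
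fixed $I$. After the sum over $U\setminus I$, the remaining weight equals
$\alpha^{\abs J}(1-\alpha)^{\abs{I\setminus J}}$, by the constraint $\abs J=\abs{I\cap U}$. We now
drop this constraint. The sum over $I\cap U$ gives
$\prod_{i\in I}(\theta_i(I)+\gamma_i+\gamma_i')$, which does not depend on $J$, and the weights of
the sets $J\subset I$ add up to one. By Lemma~\ref{lem:sum} with $\beta=\gamma+\gamma'$ and by
\eqref{eq:ends},
\[
 \sum_U\alpha^{\abs U}(1-\alpha)^{n-\abs U}\,\E\widehat Z(U)\le\ee^{Cd(K+\ell)}Z([n]).
\]
Integration over $\alpha$ turns the weight into $(n+1)^{-1}\binom n{\abs U}^{-1}$. Since
$\log(n+1)\le d\ell$, the claim follows from \eqref{eq:tilt} and \eqref{eq:W}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:det}]
We construct sets $[n]=U_n\supset\dots\supset U_0=\emptyset$ with $\abs{U_m}=m$, and we write
$Z_m=Z(U_m)$ and $V_m=V(U_m)$. The index removed from $U_m$ will depend only on the rows
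outside $U_m$, the earlier choices and independent randomness. Given the past, the rows in
$U_m$ therefore keep their original law, and Lemma~\ref{lem:row} applies at each step.

By Markov's inequality, $\log(Z_0/Z_n)\le t$ with probability at least $1-\ee^{-t}$. In view of
\eqref{eq:ends} and Proposition~\ref{pro:per}, it remains to bound $\log(Z_n/Z_0)$ from above.

(ii) We remove an index with the smallest $r_i(U_m)$. By Lemma~\ref{lem:A}, it satisfies
$r_i\le\min\{1,\Theta^2N/m\}$. Multiplying the bounds of Lemma~\ref{lem:row}, we obtain
\[
 \E(Z_n/Z_0)^\vartheta\le\exp\big(C\vartheta N\log(\ee n/N)+CN\big),
\]
with $C$ depending on $\mu$ and $\Theta$. Markov's inequality gives \eqref{eq:E2}.

(i) Let $r_*=\Lambda^{-2/3}$ and $K=\exp\sqrt{\ell/r_*}\ge\ee$. Let $m_*$ be the first value
of $m$, going down from $n$, at which $m\le d$ or $V_m>r_*m/2$. For $m>m_*$ we remove a
uniformly chosen element of $\{i\in U_m:r_i\le r_*\}$. The size of this set is at least
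\begin{equation}\label{eq:good}
 m-\frac{V_m}{r_*}\ge\max\Big\{\frac m2,\ m\exp\Big(-\frac{2V_m}{r_*m}\Big)\Big\}.
\end{equation}
For $m\le m_*$ we remove the smallest index. We set
\[
 H_m=\sum_{k>m\vee m_*}\frac{V_k}{r_*k}.
\]

For $r\le r_*$ we have $r^{3/2}\le64\vartheta r/r_*$. By Lemma~\ref{lem:row} and
\eqref{eq:good}, the conditional mean of $(Z_m/Z_{m-1})^\vartheta$ is thus at most
$\exp(C\vartheta V_m/(r_*m))$ if $m>m_*$. It is at most $\ee^C$ if $m\le m_*$. Hence
$(Z_n/Z_m)^\vartheta\exp(-C\vartheta H_m-C(m_*-m)_+)$ is a nonnegative supermartingale as $m$
decreases. By the maximal inequality, with probability at least $1-\ee^{-t}$,
\begin{equation}\label{eq:loss}
 \log(Z_n/Z_m)\le CH_m+C\Lambda\big((m_*-m)_++t\big)\qquad\text{for all }m.
\end{equation}

Next we compare our order with a uniformly random one. Condition on $X$ and consider a
sequence of $n-m$ removals along which $m\ge m_*$. By \eqref{eq:good}, its probability is at
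most $\ee^{2H_m}m!/n!$. At most $(n-m)!$ sequences lead to a given set $U_m$. So
Proposition~\ref{pro:key} implies
\[
 \E\sum_{m\ge m_*}\ee^{-2H_m}(1+K)^{V_m}Z_m\le\ee^{Cd(K+\ell)}Z_n .
\]
We apply Markov's inequality and combine the result with \eqref{eq:loss}. With probability at
least $1-2\ee^{-t}$, both \eqref{eq:loss} and
\begin{equation}\label{eq:V}
 V_m\log K\le C(H_m+G)\quad\text{for all }m\ge m_*,\qquad G=d(K+\ell)+\Lambda t,
\end{equation}
hold. On this event, for $m>m_*$,
\[
 H_{m-1}+G\le(H_m+G)\Big(1+\frac C{r_*m\log K}\Big).
\]
Since $\sum_{d<m\le n}1/m\le\ell=r_*(\log K)^2$, iteration gives $H_{m_*}+G\le K^CG$. By the
definition of $m_*$ and \eqref{eq:V}, we also get
$m_*\le d+2V_{m_*}/r_*\le K^CG/r_*$. Each of $\ell$, $\Lambda$ and $1/r_*$ is at most
$(\log K)^3$. Hence \eqref{eq:loss} with $m=0$ gives $\log(Z_n/Z_0)\le K^C(d+t)$. This is
\eqref{eq:E1}, because $\log K=\Lambda^{1/3}\sqrt\ell$.
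\end{proof}

\subsection{Local inhomogeneous circular law}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $\Psi(z)=\log\abs{\det(X-z)}^2-L(\abs z^2)$. Since $\Delta\log\abs z^2=4\pi\delta_0$,
\[
 \mathrm{Err}(f)\le\frac1{4\pi n}\int_\C\abs{\Delta f(z)}\,\abs{\Psi(z)}\,\di^2z .
\]
In both cases $\cE(t)=\cE_0+\cE_1t$ is affine in $t$. Let
$\xi(z)=(\abs{\Psi(z)}-\cE_0)_+/\cE_1$. Theorem~\ref{thm:det} gives $\E\,\ee^{\xi(z)/2}\le4$ for
all nonzero $z\in\supp\Delta f$. We may assume $f\ne0$. Let $\bar\xi$ be the average of $\xi$
against the probability density $\abs{\Delta f}/\norm{\Delta f}_{L^1}$. By Jensen's inequality,
$\E\,\ee^{\bar\xi/2}\le4$. So $\bar\xi\le2t$ with probability at least $1-4\ee^{-t}$, and then
$\mathrm{Err}(f)\le(4\pi n)^{-1}\cE(2t)\norm{\Delta f}_{L^1}$. This implies \eqref{eq:main}.
\end{proof}

\appendix
\section{Proof of Lemma~\ref{lem:row}}\label{app}

We condition on the exposed rows and write $r=r_i$ and $\chi=(\chi_{ij})_{j=1}^n$. The ratio
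in the lemma is
\[
 R=y_i^*B_iy_i=\norm{a+M\chi}^2,\qquad a=B_i^{1/2}\,\E y_i,\quad M=B_i^{1/2}D_i^{1/2}.
\]
Here $\norm a^2+\norm M_{\mathrm{HS}}^2=1$ and $\norm M^2=r$. We may assume $r>0$.

\emph{Step 1: Concentration.} Let $\Gamma=M^*M$. Then $\norm{M^*a}^2\le r$,
$\norm\Gamma_{\mathrm{HS}}^2\le r$ and
\[
 R-1=\sum_j\Gamma_{jj}(\abs{\chi_j}^2-1)+2\operatorname{Re}\langle M^*a,\chi\rangle
 +\sum_{j\ne k}\Gamma_{jk}\overline{\chi_j}\chi_k=:R_1+R_2+R_3 .
\]
By (B), $\E R_1^2\le\mu r$. For martingale differences, Burkholder's inequality gives
$\norm{\sum_j\xi_j}_{L^4}^2\le C\sum_j\norm{\xi_j}_{L^4}^2$. Applying this once to $R_2$ and
twice to $R_3$, we get $\E R_2^4+\E R_3^4\le Cr^2$. From $\ee^{-x}\le1-x+x^2/2$ for $x\ge0$
we get $\E\,\ee^{-sR_1}\le\ee^{s^2\mu r/2}$ for $s\ge0$, and so
$\P(R_1\le-1/4)\le\ee^{-c/r}$. Consequently,
\begin{equation}\label{eq:conc}
 \E(R-1)^2\le Cr,\qquad\P(R<1/2)\le Cr^2 .
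\end{equation}

\emph{Step 2: A negative moment.} Let $\xi=h_0+\sum_jh_j\chi_j$ with
$\abs{h_0}^2+\norm h^2=1$, where $h=(h_j)_{j=1}^n$. We claim that
\begin{equation}\label{eq:ball}
 \P(\abs\xi\le\eps)\le C\eps^{1/(4\Lambda)}\qquad\text{for all }\eps>0 .
\end{equation}
It suffices to consider $\eps\le1/16$. If some $\abs{h_j}\ge\eps^{1/2}$ with $j\ge1$, we condition on
the other variables and use (C). If $\norm h\le\eps^{1/4}$, then $\abs{h_0}\ge3/4$, and Chebyshev's
inequality gives the bound $C\eps^{1/2}$. In the remaining case, the real or the imaginary part of
$\xi$ has variance at least $\norm h^2/2$. The Berry--Esseen theorem then gives the bound
$C(\eps+\max_{j\ge1}\abs{h_j})/\norm h\le C\eps^{1/4}$. This proves \eqref{eq:ball}, and hence
$\E\abs\xi^{-8\vartheta}\le C$.

Normalizing the coordinates of $a+M\chi$, we can write $R$ as a convex combination of
variables $\abs\xi^2$ of this form. By convexity, $\E R^{-4\vartheta}\le C$.

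\emph{Step 3: Conclusion.} Taylor's formula shows that for all $x>0$
\[
 x^{-\vartheta}\le1-\vartheta(x-1)+4\vartheta(x-1)^2+x^{-\vartheta}\mathbf 1(x<1/2).
\]
We take expectations at $x=R$. By $\E R=1$, \eqref{eq:conc} and H\"older's inequality,
\[
 \E R^{-\vartheta}\le1+C\vartheta r+(\E R^{-4\vartheta})^{1/4}\,\P(R<1/2)^{3/4}
 \le1+C\vartheta r+Cr^{3/2}.
\]
This proves the lemma. \qed

\end{document}
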